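\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}
\newtheorem{Corollary}{Corollary}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Mbar}{\overline M}
\newcommand{\red}{\mathrm{red}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\bt}{\mathbf t}
\newcommand{\br}{\mathbf r}
\newcommand{\D}{\mathsf D}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Coeff}{Coeff}

\begin{document}

\title[The KKV formula for 5-folds]{The Katz-Klemm-Vafa formula for Calabi-Yau 5-folds over $K3$ surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

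\begin{abstract}
The Katz-Klemm-Vafa formula counts curves in the trivial line bundle over a $K3$ surface. We extend it to every line bundle, and to every rank 3 bundle with a Calabi-Yau torus action. The formulas are explicit and hold in all genera and all curve classes. More generally, we compute the reduced Gromov-Witten series of any bundle of toric Calabi-Yau 3-folds over a $K3$ surface by attaching a handle to the mirror curve of the fiber. The proof combines Hirota equations for $(-2)$-curves, the degree bound for Witten's class, and the genus 0 Yau-Zaslow formula.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

\subsection{Reduced Gromov-Witten theory}
Fix a nonsingular projective $K3$ surface $S$ and an effective class $\beta\neq0$. Curves on $S$ are counted with the reduced class $[\Mbar_{g,n}(S,\beta)]^{\red}$, of dimension $g+n$. Let
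$$\Delta=q\prod_{n\ge1}(1-q^n)^{24},\qquad
\Theta(z)=(e^{z/2}-e^{-z/2})\prod_{n\geq1}\frac{(1-q^ne^z)(1-q^ne^{-z})}{(1-q^n)^2}.$$
We write $\theta=\log\Theta$, $\theta'=d\theta/dz$, and $\D=q\,d/dq$. The genus variable is $\lambda$, and $u=i\lambda$. The formula conjectured by Katz, Klemm and Vafa \cite{KKV} and proven by Pandharipande and Thomas \cite[Theorem 1]{PT} is equivalent to
\begin{equation}\label{kkv}
\sum_{g}\lambda^{2g-2}\int_{[\Mbar_g(S,\beta)]^{\red}}(-1)^g\lambda_g
=-\sum_{k|\beta}\frac1k\Coeff_{q^{\beta^2/2k^2}}\frac1{\Delta\,\Theta(ku)^2}\,.
\end{equation}
The left side is the Gromov-Witten series of $S\times\C$. We will replace $S\times\C$ by nontrivial fibrations over $S$.

\subsection{Local $K3$ surfaces}
Let $N$ be a rank 3 bundle on $S$ with a fiberwise torus action. We assume that no weight is zero and that $\det N$ is equivariantly trivial, so the total space is a Calabi-Yau 5-fold. Write the equivariant Chern roots as $w_i+L_i$, where
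$$w_1+w_2+w_3=0,\qquad L_1+L_2+L_3=0 .$$
If $N$ does not split, two weights coincide, and we take any $L_i\in H^2(S,\C)$ which give the correct Chern classes. With $\pi$ the universal curve and $f$ the universal map, the reduced series of the 5-fold is
$$\mathsf F_\beta(N)=\sum_{g\ge0}\lambda^{2g-2}\int_{[\Mbar_g(S,\beta)]^{\red}}\frac1{e(R\pi_*f^*N)}\,.$$

For $\alpha=(\alpha_1,\alpha_2,\alpha_3)$ with sum zero, define
\begin{align*}
M(\alpha)&=2\sum_{n\ge1}\frac{q^n}{n(1-q^n)^2}\sum_i\sinh(n\alpha_i),\\
\Psi(\alpha)&=-\frac12\,\D^{-1}\Big[\Big(\sum_i\D\theta(\alpha_i)\,L_i\Big)^2+\D M(\alpha)\sum_i\theta'(\alpha_i)\,L_i^2\Big].
\end{align*}
The squares are intersection numbers on $S$. The bracket has no constant term in $q$, and $\D^{-1}q^n=q^n/n$.

\begin{Theorem}\label{main}
For every such $N$ and every effective $\beta$,
$$\mathsf F_\beta(N)=\sum_{k|\beta}\Coeff_{q^{\beta^2/2k^2}}\
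\frac{\lambda\,\exp\big(k^2\,\Psi(k\lambda w)\big)}{\Delta\ \prod_{i=1}^3\Theta(k\lambda w_i)^{1+L_i\cdot\beta}}\,.$$
\end{Theorem}

Sending two weights to infinity solves every local $K3$ 3-fold.

\begin{Corollary}\label{line}
For every line bundle $L$ on $S$ and every effective $\beta$,
\begin{multline*}
\sum_g\lambda^{2g-2}\int_{[\Mbar_g(S,\beta)]^{\red}}c_g(-R\pi_*f^*L)
=-\sum_{k|\beta}\frac1k\Coeff_{q^{\beta^2/2k^2}}\bigg[\frac{\Theta(ku)^{L\cdot\beta-2}}{(ku)^{L\cdot\beta}\,\Delta}\\
\times\exp\Big(-\frac{k^2L^2}2\Big(\D\theta(ku)+\D^{-1}\big[(\D\theta(ku))^2\big]\Big)\Big)\bigg].
\end{multline*}
\end{Corollary}

Formula \eqref{kkv} is the case $L=\mathcal O_S$.

\subsection{Handles}\label{handles}
Theorem \ref{main} follows from a geometric formula, for which we need some definitions. A \emph{spectral curve} consists of a compact Riemann surface $\Sigma$ with a choice of $\mathfrak a$-cycles, a meromorphic differential $dx$ with simple zeros, and, near each zero $a$, a primitive $x$ and a holomorphic function $y$ with $dy(a)\ne0$. Each zero has a neighborhood which is a double cover of a disk in the $x$-plane. Let $\Sigma^\circ$ be the complement of these neighborhoods.

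A \emph{handle at $a$} is a pair $(\Sigma',Y)$. The surface $\Sigma'$ is obtained from $\Sigma^\circ$ by gluing in new double covers of the same disks, with three branch points for $a$ and one branch point for each other zero. The function $Y$ is defined on the new pieces and satisfies:
\begin{enumerate}
\item[(i)] $Y$ is holomorphic, and is single valued except on the genus 1 piece, where its periods along a symplectic basis $\mathfrak a,\mathfrak b$ are $0,-u$;
\item[(ii)] $(Y-y)dx$ extends from the boundary circles to a holomorphic differential on $\Sigma^\circ$ with zero $\mathfrak a$-periods.
\end{enumerate}
Let $dz$ be the holomorphic differential on $\Sigma'$ with period $2\pi i$ on the new $\mathfrak a$-cycle and $0$ on the old ones. Set
$$q=\exp\oint_{\mathfrak b}dz,\qquad \nu=-\frac1{2\pi i\,u}\oint_{\mathfrak a}Y\,dx .$$
We will see that, for small $u$, the handles near $\Sigma$ form a family with coordinate $q$, or equivalently $\nu$. At $q=\nu=0$, the surface is $\Sigma$ with two points $p_\pm$ identified, where
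$$x(p_+)=x(p_-),\qquad y(p_+)-y(p_-)=u .$$

We attach a function and a 1-form to this family. The function $\Phi_a(\nu)$ is defined by
\begin{equation}\label{Phi}
\partial_\nu^2\Phi_a=-\log q,\qquad \Phi_a(0)=0,\qquad \partial_\nu\Phi_a(0)=\frac1u\int_{p_-}^{p_+}x\,dy .
\end{equation}
Let $a_j$ be the zeros of $dx$ on $\Sigma'$, with local coordinates $x=x_j+\zeta_j^2/2$. Write the normalized Bergman kernel of $\Sigma'$ near $a_j$ as
$\big((\zeta_j-\zeta_j')^{-2}+\cB^{\reg}\big)d\zeta_jd\zeta'_j$.
The Bergman tau function \cite{KK} is defined up to scale by $\partial\log\tau/\partial x_j=-\cB^{\reg}(a_j,a_j)$. The 1-form is
\begin{equation}\label{mu}
\mu_a=\mathrm{const}\cdot\frac{d\nu}{\tau^{12}\prod_j\frac{dY}{d\zeta_j}(a_j)}\,.
\end{equation}
With $\mathsf E$ the prime form of $\Sigma$, the constant is fixed by
\begin{equation}\label{lead}
\mu_a\sim\frac{u}{\mathsf E(p_+,p_-)^2\big(dy(p_+)dx(p_-)-dy(p_-)dx(p_+)\big)}\,\frac{dq}{q^2}\qquad(q\to0).
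\end{equation}

\subsection{Toric fibers}
Let $X$ be a nonsingular semi-projective toric Calabi-Yau 3-fold, and let $T$ be the 2-dimensional torus preserving the volume form. As equivariant parameters we take two tangent weights $w=(w_1,w_2)$ at a fixed point. A principal $T$-bundle on $S$ with Chern classes $L=(L_1,L_2)$ has an associated $X$-bundle
$$Z\to S,$$
which is a Calabi-Yau 5-fold. Equivariant lifts $D_i$ of a nef basis of $\mathrm{Pic}(X)$ define divisors on $Z$. Let $\mathsf F_\beta(Z)$ be the series of connected reduced $T$-equivariant invariants of $Z$ in the classes $[C]$ lying over $\beta$, weighted by $\lambda^{2g-2}\prod_i Q_i^{D_i\cdot[C]}$.

Let $\Sigma$ be the compactified mirror curve of $X$, with the mirror map and $\mathfrak a$-cycles of \cite{FLZ}, for small $Q$ and general $w$. In coordinates $(V,W)\in(\C^*)^2$, set
$$dx=-w_1\,d\log V-w_2\,d\log W,\qquad y=\frac i{w_2}\log V .$$
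As $Q\to0$, the curve breaks into pairs of pants indexed by the fixed points $a\in X$. Each contains one zero of $dx$, also denoted $a$. The coordinates are chosen so that the residues of $-dx$ on this pair of pants are the tangent weights $w_{a,j}$. We normalize $x$ near $a$ so that $x(a)$ is the canonical coordinate of the quantum cohomology of $X$ with asymptotics
\begin{equation}\label{canon}
x(a)=\sum_iD_i|_a\log Q_i-\sum_jw_{a,j}\log w_{a,j}+O(Q).
\end{equation}
At fixed $Q$ and $u$, the function $\Phi_a$ depends on $(\nu,w)$. We evaluate it on cohomology classes of $S$ by Taylor expansion.

\begin{Theorem}\label{toric}
For every such $Z$ and every effective $\beta$,
$$\mathsf F_\beta(Z)=\sum_{k|\beta}\frac1k\sum_a\Res_{q=0}\Big[\mu_a\,\exp\int_S\Phi_a\Big(\nu+\frac\beta k,\ w+kL\Big)\Big]_{u=ik\lambda}$$
as Laurent series in $\lambda$.
\end{Theorem}

Our method needs the fiber to be toric and the surface $S$ to be fixed. We do not treat families of $K3$ surfaces.

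\subsection{Past work}
Formula \eqref{kkv} was proven in genus 0 in \cite{BL,KMPS}, for primitive classes in \cite{MPT}, and in general in \cite{PT}. Only the genus 0 case is used here.

Oberdieck and Pandharipande conjectured a multiple cover formula for all descendent invariants of $S$ in \cite{OP1}. Divisibility 2 is treated in \cite{BB}. In \cite{OP2}, they prove the formula for linear Hodge integrals with point insertions, and they derive the general case from a conjectural relative GW/P correspondence. Oberdieck \cite{Ob} conjectured a closed form for the primitive stationary invariants. Our proof passes through a formula for the full descendent potential, Theorem \ref{desc}, whose shape is suggested by these two conjectures and which contains both.

The equivariant theory of Calabi-Yau 5-folds is developed by Brini and Schuler \cite{BS}; see also \cite{GPS,Sch}. The all genus mirror theorem for $X$ itself is due to Eynard and Orantin \cite{EO} and to Fang, Liu and Zong \cite{FLZ}.

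Several ideas are borrowed. Degeneration along a $(-2)$-curve goes back to Abramovich and Bertram \cite{AB}. The KdV hierarchy plays a similar role in the blow-up formulas of Donaldson theory \cite{EGM}. Our local model is a genus 1 solution of the Whitham hierarchy \cite{Kr}. Relations were first extracted from the degree of Witten's class by Pandharipande, Pixton and Zvonkine \cite{PPZ}.

\subsection{Guide to the proof}
\begin{enumerate}
\item[(i)] A $(-2)$-curve on $S$ imposes linear Hirota equations on the descendent potential (Section \ref{hir}).
\item[(ii)] A handle on a single disk produces a series which satisfies the same equations (Section \ref{local}).
\item[(iii)] Twisting this series by the Givental operator of a spectral curve glues the handle into the curve (Section \ref{glue}).
\item[(iv)] The Hirota equations reduce the comparison of the two series to descendents of $1$. These are fixed by applying (iii) to the spectral curve of Witten's class (Section \ref{compare}).
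\item[(v)] Applying (iii) to the mirror curve proves Theorem \ref{toric}, and a calculation for $\C^3$ proves Theorem \ref{main} (Section \ref{end}).
\end{enumerate}

\section{Hirota equations}\label{hir}

\subsection{Descendent potentials}
Let $H=H^*(S,\C)$ and $\hbar=\lambda^2=-u^2$. With $\mathsf p$ the point class, write
$$\bt_k=t_k+\br_k+s_k\mathsf p\ \in\ H^0\oplus H^2\oplus H^4 .$$
The reduced descendent potential is
$$\cF_\beta(\bt)=\sum_g\hbar^{g-1}\Big\langle\exp\sum_k\tau_k(\bt_k)\Big\rangle^{\red}_{g,\beta}.$$
Let $f_g(t)$ be the genus $g$ descendent potential of a point. The disconnected series of constant maps to $S$ is
$$\cD_0=\exp\Big(\frac1\hbar\int_Sf_0(\bt)+24f_1(t)\Big).$$
At $t_0=0$, it is independent of $\br$ and $s$. Let $\partial_k(\gamma)$ be the derivative in $\bt_k$ in the direction $\gamma\in H$, and let
$$\cL_\gamma=\partial_0(\gamma)-\sum_k\partial_k(\gamma\,\bt_{k+1})-\frac1{2\hbar}\int_S\gamma\,\bt_0^2 .$$
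Then $\cL_\gamma\cD_0=0$ for all $\gamma$. We use three standard properties, see \cite[Section 1.2]{Ob}.
\begin{enumerate}
\item[(P1)] $\cL_\gamma(\cD_0\cF_\beta)=(\int_S\gamma\beta)\,\cD_0\cF_\beta$ for $\gamma\in H^0\oplus H^2$.
\item[(P2)] $\cF_\beta$ satisfies the dilaton equation. At $\br=s=0$, its genus $g$ part is homogeneous of weight $g$, where $t_k$ has weight $k-1$.
\item[(P3)] For effective $\beta$, the invariants depend only on the divisibility of $\beta$ and the intersection numbers among $\beta$ and the insertions. They vanish if the primitive class underlying $\beta$ has square less than $-2$.
\end{enumerate}

\subsection{Series of Hirota type}
Let $W$ be a power series in $r_0,r_1,\ldots$, whose coefficients may depend on other variables. We use the coordinates
$$R_{2k+1}=\frac{r_k}{u\,(2k+1)!!}\,.$$
We say $W$ is \emph{of Hirota type} if, for all $l\ge0$,
\begin{equation}\label{hirota}
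\Res_\zeta\ \zeta^{2l}\exp\Big(2\sum_jR_j\zeta^j\Big)\,W\Big(R_j-\frac1{j\zeta^j}\Big)\,d\zeta=0 .
\end{equation}
These are linear equations, each involving finitely many coefficients of $W$. They are preserved by all linear operations in the other variables. The Witten-Kontsevich theorem \cite{Kon} states that
\begin{equation}\label{WK}
\mathsf T(t+wr)\,\mathsf T(t-wr),\qquad \mathsf T(t)=\exp\sum_g(uw)^{2g-2}f_g(t),
\end{equation}
is of Hirota type. By direct substitution, so are $1$ and $r_0^2$.

\begin{Lemma}\label{rigid}
If $W$ is of Hirota type and $\partial_{r_0}^2W=0$, then $W$ is independent of $r$.
\end{Lemma}

\begin{proof}
The equations are homogeneous for $\deg R_j=j$, so we may assume $W=aR_1+b$ with $a,b$ polynomials in $R_3,R_5,\ldots$. Let $\tilde a,\tilde b$ be their shifts as in \eqref{hirota}, and let $e=\exp(2\sum_{j\geq3}R_j\zeta^j)$. The coefficient of $R_1^n$ in \eqref{hirota} gives
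$$\Res_\zeta\ \zeta^{2l+n}\,e\cdot\big((\tfrac n2-1)\zeta^{-1}\tilde a+\tilde b\big)\,d\zeta=0 .$$
Every value $2l+n\geq2$ arises from two values of $n$. Hence $\tilde a$ and $\tilde b$ have poles of order at most 2 in $\zeta$. If $R_j$ is the first variable occurring in $a$, the coefficient of $\zeta^{-j}$ in $\tilde a$ is $-\partial_{R_j}a/j\ne0$. Since $j\ge3$, the polynomial $a$ must be constant, and likewise $b$. The equation for $l=n=0$ then gives $a=0$.
\end{proof}

\subsection{The quadric}
Let $H_1,H_2$ be the two rulings of $\PP^1\times\PP^1$.

\begin{Lemma}\label{quadric}
Consider the disconnected series of $\PP^1\times\PP^1$ with the insertion $\exp\sum_k\tau_k\big(t_k+r_k(H_1-H_2)\big)$ and any further descendents of $H_1+H_2$ and $\mathsf p$. Its sum over the classes of a fixed total degree is of Hirota type.
\end{Lemma}

\begin{proof}
Let a torus act on the factors with weights $w,w'$, and lift $H_i$ as half the first Chern class of the corresponding factor. There are fixed points $o,o'$ with weights $\pm(w,w')$ and two \emph{saddles} with weights $\pm(w,-w')$. The invariants are polynomials in $w,w'$, so it suffices to prove the claim at $w=w'$. There, $H_1-H_2$ vanishes at $o,o'$ and restricts to $\pm w$ at the saddles. The classes $H_1+H_2$ and $\mathsf p=(H_1+H_2)^2/2$ vanish at the saddles.

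Localization \cite{GP} gives a sum over ordered lists of edges. An edge is specified by a degree, an end in $\{o,o'\}$, and a saddle. Each fixed point contributes its disconnected vertex series, with the usual unstable terms.

The only factors with a pole at $w=w'$ come from an unmarked 2-valent vertex at a saddle which joins an edge from $o$ to an edge from $o'$ of the same degree $d$. The factor is $\pm d/(w-w')$. Such a pair of edges can be routed through either saddle, and the two routes differ by exchanging $w$ and $w'$ in its edge and flag weights. The sum over the routes of all such pairs is therefore regular at $w=w'$. Its value there is independent of $r$ and does not involve the other vertices at the saddles.

For the remaining edges, we may set $w=w'$ directly. Their weights are then independent of the choice of saddle. By Mumford's relation, the saddles contribute $\mathsf T(t^+)$ and $\mathsf T(t^-)$, where $t^\pm=t\pm wr$. A flag on a stable vertex acts by a derivative in $t^\pm$. A flag on an unstable vertex contributes a constant or a linear function of $t^\pm$. After summing over the choice of saddle for each edge, only
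$$\partial_{t^+}+\partial_{t^-}=\partial_t\qquad\text{and}\qquad t^++t^-=2t$$
appear. So the series is obtained from \eqref{WK} by operations in $t$ alone.
\end{proof}

\subsection{Degeneration}

\begin{Proposition}\label{geomhir}
Let $E\subset S$ be a nonsingular rational curve, and let $A$ be an ample class. Suppose $\beta\in\mathrm{Pic}(S)$ is not in the rational span of $A$ and $E$. If all $\br_k$ are orthogonal to $E$, then
\begin{equation}\label{string}
\sum_{j\in\mathbb Z}(\cD_0\cF_{\beta+jE})(\bt+rE)
\end{equation}
is of Hirota type.
\end{Proposition}

\begin{proof}
The sum is finite by (P3). Deform $(S,A,E)$ over a curve transverse to the Noether-Lefschetz locus of $\beta$. In the classes $\beta+jE$, the virtual class of this family is the reduced class of $S$, see \cite{KT,MP2}. Domains with two nonconstant connected components contribute zero: one component is confined to $S$, and the ordinary virtual class of the other vanishes on $S$. Hence \eqref{string} is the disconnected series of the family.

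Degenerate the family to the normal cone of $E$. The new component is the Hirzebruch surface $\mathbb F_2$, attached along its positive section $E_\infty$. We lift $E$ to the negative section of $\mathbb F_2$. The pull-backs of $\br_k$ and $\mathsf p$ vanish on $\mathbb F_2$. By the degeneration formula \cite{Li}, \eqref{string} is a linear combination, with coefficients independent of $r$, of the relative series $Z_\eta(t,r)$ of $(\mathbb F_2,E_\infty)$. Here $\eta$ is a relative condition, and we sum over all classes of degree $|\eta|$ on $E_\infty$.

It remains to show that each $Z_\eta$ is of Hirota type. The surface $\mathbb F_2$ deforms to $\PP^1\times\PP^1$, with $E$ and $E_\infty$ becoming $H_1-H_2$ and $H_1+H_2$. Degenerate $\mathbb F_2$ to the normal cone of $E_\infty$. The series of Lemma \ref{quadric} in degree $d$ become combinations of the $Z_\eta$ with $|\eta|\le d$, again with coefficients independent of $r$. The coefficients with $|\eta|=d$ are fiber class invariants. At $t=0$ their matrix has full rank, by the triangularity of the descendent/relative correspondence \cite[Section 2.4]{MP1}. We conclude by induction on $d$.
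\end{proof}

\section{Handles: local theory}\label{local}

\subsection{Local curves}\label{loccurves}
A \emph{local curve} is a double cover of a disk in the $x$-plane with one or three branch points near the center $x=0$. Near its boundary, $\zeta=\sqrt{2x}$ is a coordinate. A differential there which is odd under $\zeta\mapsto-\zeta$ is a combination of
$$\phi_k=\frac{\zeta^{2k}}{(2k-1)!!}\,d\zeta\qquad\text{and}\qquad\phi^k=\frac{(2k+1)!!}{\zeta^{2k+2}}\,d\zeta\qquad(k\geq0).$$
We call the coefficients of the $\phi_k$ its \emph{regular part}, and those of the $\phi^k$ its \emph{polar part}. We regard both as vectors in the Hilbert spaces given by the $L^2$ norm on the boundary.

A local curve of genus 1 lies in the torus $\C/(2\pi i\mathbb Z+\mathbb Z\log q)$, with
$$x=x_0+\tfrac12c^2\wp(z),\qquad \wp=-\theta''-2G_2,\qquad G_2=-\tfrac1{24}\D\log\Delta .$$
Let $t$ be given with $t_0$ small and $t_1\neq1$. We seek such a curve and an odd function $Y$ on it, with periods $0,-u$, for which
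\begin{equation}\label{locprob}
Y\,dx=\phi_1-\sum_kt_k\phi_k-\sum_kB_k\phi^k
\end{equation}
for some $B_k$. The odd functions with these periods are
$$Y=u\theta'(z)+uP(x)\,dx/dz,$$
where $P$ is holomorphic on the disk.

Put $z=uv$ and $c=u\sigma$. The functions $u\theta'(uv)$ and $u^2\wp(uv)$ are holomorphic in $(u^2,q)$, and they reduce to $v^{-1}$ and $v^{-2}$ at $u=0$. At $u=x_0=0$, we have $Y=(\zeta-P\zeta^3)/\sigma$, and the derivative of $(x_0,\sigma,P)\mapsto t$ is triangular and invertible. By the implicit function theorem, \eqref{locprob} has a unique solution, holomorphic in $(t,u^2,q)$, for small $u$ and $q$.

At $u=0$, and also at $q=0$, the normalized curve solves \eqref{locprob} in genus 0. For that solution it is classical \cite{DW} that
\begin{equation}\label{DW}
B_k=\partial_{t_k}f_0,\qquad \frac{dY}{d\zeta_1}(a_1)=e^{-24f_1},
\end{equation}
where $a_1$ is the ramification point. At $q=0$, the points $p_\pm$ are $\operatorname{Re}z=\pm\infty$.

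The period $\nu$ vanishes at $q=0$, and the Fourier expansion of $\wp$ gives $\nu=\hbar\sigma^2\D G_2+O(u^4)$. So $\nu/\hbar$ may replace $q$ as a coordinate. Derivatives in $t$ are always taken at fixed $\nu$.

\subsection{The potential}
Let $\omega_k$ be the differential on the torus with zero $\mathfrak a$-period, with a pole only at $z=0$, and with the expansion below. We define $A$ and $C$ by
$$\omega_k=\phi_k+\sum_lC_{kl}\phi^l,\qquad -\frac{dz}u=\sum_kA_k\phi^k .$$
By the Riemann bilinear relations, $\oint_{\mathfrak b}\omega_k=-uA_k$, and the Bergman kernel of the torus is
\begin{equation}\label{kernel}
\cB_{\loc}=-\theta''(z-z')\,dz\,dz'=\frac{d\zeta\,d\zeta'}{(\zeta-\zeta')^2}+\sum_{k,l}C_{kl}\,\phi^k(\zeta)\phi^l(\zeta') .
\end{equation}
We define $\omega_k$, $C$ and $\cB_{\loc}$ in the same way in genus 0, and set $A=0$ there.

A variation of $Ydx$ at fixed $x$ is single valued and holomorphic on the local curve. It is determined by its regular part and its $\mathfrak a$-period. Hence
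\begin{equation}\label{vary}
\partial_{t_k}(Ydx)=-\omega_k,\qquad\partial_\nu(Ydx)=-u\,dz ,
\end{equation}
and so $\partial_{t_l}B_k=C_{kl}$ and $\partial_\nu B_k=\hbar A_k$. Define $\Phi(\nu,t)$ by \eqref{Phi}, with $y$ the genus 0 solution.

\begin{Lemma}\label{pot}
We have $\partial_{t_k}(f_0+\hbar\Phi)=B_k$.
\end{Lemma}

\begin{proof}
The two sides agree at $\nu=0$ by \eqref{DW}. Their first $\nu$-derivatives agree at $\nu=0$, because
$$\partial_{t_k}\int_{p_-}^{p_+}x\,dY=\int_{p_-}^{p_+}\omega_k=uA_k .$$
Finally, \eqref{vary} gives $u\,\partial_{t_k}dz=\partial_\nu\omega_k$. Taking $\mathfrak b$-periods yields $\partial_{t_k}\log q=-\partial_\nu A_k$, so the second $\nu$-derivatives agree everywhere.
\end{proof}

\subsection{The measure}
Let $a_1,a_2,a_3$ be the half-periods, and let a subscript $z$ denote $d/dz$. Define
\begin{equation}\label{muloc}
\mu_{\loc}=-\frac{u^2\,e^{-24f_1(t)}\,d\nu}{c^3\,\Delta\,\prod_jY_z(a_j)}\,.
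\end{equation}

\begin{Lemma}\label{leadloc}
The form $\hbar q^2\mu_{\loc}$ is holomorphic in $(t,u^2,q)$. As $q\to0$, the form $\mu_{\loc}$ satisfies \eqref{lead} for the prime form $\mathsf E_0$ of the genus 0 solution.
\end{Lemma}

\begin{proof}
The function $u^{-3}\prod_jY_z(a_j)$ is holomorphic and vanishes at $q=0$. At $u=0$, it equals $-\prod_j(\wp(a_j)+2G_2)=-q+O(q^2)$. This proves the first claim.

At $q=0$, translate $x$ so that the branch point is $0$. Then $\zeta=\frac c2\coth\frac z2$, and therefore
$$\mathsf E_0^2\,dx(p_+)dx(p_-)=-c^4/4,\qquad Y_z(\pi i)=c\,e^{-24f_1}/4 .$$
Let $y'_\pm$ be the values of $dY/dx$ at $p_\pm$. Near the vanishing cycle, up to constants and higher order terms,
$$x=\tfrac12c^2(e^z+qe^{-z}),\qquad Y=\tfrac12c^2(y'_-e^z+y'_+qe^{-z}).$$
So $-u\nu\sim\frac14c^4q\,(y'_+-y'_-)$, and the product of $Y_z$ over the other two half-periods is asymptotic to $-\frac14c^4q\,(y'_+-y'_-)^2$. Substitution in \eqref{muloc} gives \eqref{lead}.
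\end{proof}

\subsection{The series $\cP_\beta$}
For $\beta\in H^2(S,\mathbb Z)$, define
$$\cP_\beta(\bt;u)=\Res_{q=0}\ \mu_{\loc}\,\exp\int_S\Phi(\nu+\beta,\bt).$$
By Lemma \ref{pot},
\begin{multline}\label{gauss}
\int_S\Big(\frac{f_0(\bt)}\hbar+\Phi(\nu+\beta,\bt)\Big)\\
=-\frac{\beta^2}2\log q+\sum_kA_k\,\br_k\cdot\beta+\frac1\hbar\sum_kB_ks_k+\frac1{2\hbar}\sum_{k,l}C_{kl}\,\br_k\cdot\br_l .
\end{multline}
At $u=0$, the coefficients $B$ and $C$ are derivatives of $f_0$. Hence $\hbar\cP_\beta$ is a power series in $\hbar$ and $\bt$. By Lemma \ref{leadloc}, it vanishes if $\beta^2<-2$.

\begin{Proposition}\label{cand}
The series $\cP_\beta$ satisfies \textup{(P1)} and \textup{(P2)}. If $E^2=-2$ and all $\br_k$ are orthogonal to $E$, then $\sum_j(\cD_0\cP_{\beta+jE})(\bt+rE)$ is of Hirota type.
\end{Proposition}

\begin{proof}
The vector field $\partial_{t_0}-\sum_k t_{k+1}\partial_{t_k}$ translates the solution of \eqref{locprob} in the $x$-direction. It preserves $q$ and $\mu_{\loc}$, and by \eqref{Phi} it sends $\Phi$ to $\nu$. Therefore, for every $\gamma\in H$,
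\begin{equation}\label{flow}
\cL_\gamma\ \text{ multiplies the integrand of }\cD_0\cP_\beta\text{ by }\int_S\gamma\,(\nu+\beta).
\end{equation}
This proves (P1). Scaling $Y$ and $u$ by a common factor preserves $\nu$, $\Phi$ and $\mu_{\loc}$, which is the dilaton equation. Scaling $\zeta$, $Y$ and $u$ by $\rho$ multiplies $t_k$ by $\rho^{2-2k}$ and $\mu_{\loc}$ by $\rho^{-2}$. This proves (P2).

Write $A(r)=\sum A_kr_k$ and $C(r)=\sum C_{kl}r_kr_l$. By \eqref{gauss}, the sum over $j$ of the integrands is a factor independent of $r$ times
$$W(r)=e^{C(r)/u^2}\sum_{n\equiv\beta\cdot E\ (2)}q^{n^2/4}e^{nA(r)} .$$
The shift in \eqref{hirota} adds $u\int_\infty^\zeta\phi^k$ to $r_k$. Integrating \eqref{kernel} twice and restricting to the diagonal gives
$$\exp\Big(\sum_{k,l} C_{kl}\int_\infty^\zeta\phi^k\int_\infty^\zeta\phi^l\Big)d\zeta=-\frac{c\,dz}{\Theta(z)^2}\,.$$
So the form in \eqref{hirota} is a constant multiple of
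$$x^l\,\exp\Big(\frac2u\sum_kr_k\int^z\omega_k\Big)\sum_nq^{n^2/4}e^{n(A(r)-z)}\ \frac{dz}{\Theta(z)^2}\,.$$
This form is invariant under $z\mapsto z+2\pi i$. Under $z\mapsto z+\log q$, its last three factors are multiplied by $e^{-2A(r)}$, $q^{-1}e^{2A(r)-2z}$ and $qe^{2z}$. Each coefficient in $r$ is thus a meromorphic differential on the torus with a single pole, and its residue vanishes.
\end{proof}

\section{Handles: gluing}\label{glue}

\subsection{Existence}
Let $\Sigma$ be a spectral curve, and write $x=x(a)+\zeta^2/2$ near each zero $a$. Define $t^a$ by writing the odd part of $y\,dx$ as $\phi_1-\sum_k t^a_k\phi_k$. Then $t^a_0=0$ and $t_1^a\neq1$. Near $(a,b)$, subtract $\delta_{ab}\,d\zeta d\zeta'/(\zeta-\zeta')^2$ from the Bergman kernel of $\Sigma$, and write the part which is odd in both variables as
$$\sum_{k,l}K^{ab}_{kl}\,\phi_k(\zeta)\phi_l(\zeta').$$
Integration against the Bergman kernel gives the following principle.
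\begin{enumerate}
\item[$(\star)$] For any collection $\pi$ of polar parts, there is a unique holomorphic differential on $\Sigma^\circ$ with zero $\mathfrak a$-periods whose odd parts have polar parts $\pi$ and whose even parts are holomorphic on the disks. Its regular parts are $K\pi$.
\end{enumerate}
The even parts are holomorphic multiples of $dx$, so they extend over any local curve.

Apply $(\star)$ to $(Y-y)dx$. A handle at $a$ is then the same as a collection of solutions of \eqref{locprob}, of genus 1 at $a$ and genus 0 elsewhere, at times $t^*$ satisfying
\begin{equation}\label{fixed}
t^*=t+KB(t^*).
\end{equation}
At $t^*=t$, both $B$ and $C$ vanish if $u=0$ or $\nu=0$. The implicit function theorem therefore produces the family of Section \ref{handles}, with $t^*=t$ at $\nu=0$. It is the only family of handles which tends to $(\Sigma,y)$ away from $a$ as $u\to0$ with $q$ fixed.

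\subsection{The tau function in genus 1}
Suppose $\Sigma'$ is a torus. Let $m_p$ be the order of $dx$ at $p$. Take $\xi_p=\zeta_j$ at a zero $a_j$, and let $\xi_p$ be any fixed local coordinate of $\Sigma^\circ$ at a pole. The following formula is known on Hurwitz spaces \cite{KK}. We include a proof since $dx$ may have residues.

\begin{Lemma}\label{tau1}
We have $\tau^{12}=\mathrm{const}\cdot\Delta\prod_p\big(\frac{d\xi_p}{dz}(p)\big)^{m_p}$.
\end{Lemma}

\begin{proof}
Let $\partial=\partial/\partial x_j$ at fixed $x$, and expand $z-z(a_j)=z_1\zeta_j+z_2\zeta_j^2+z_3\zeta_j^3+\cdots$. The function $\partial z$ has no $\mathfrak a$-period, and its only pole is $-z_1/\zeta_j$. So
$$\partial z=-z_1^2\,\theta'(z-z(a_j))+\mathrm{const}.$$
We read off $\partial\log q=z_1^2$ and, for $p\neq a_j$,
$$\partial\log\frac{dz}{d\xi_p}=-z_1^2\,\theta''(z(p)-z(a_j)),\qquad \partial\log z_1=\frac{4z_3}{z_1}-\frac{z_2^2}{z_1^2}+2G_2z_1^2 .$$
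Expanding $(\log x_z)''=\sum_pm_p\theta''(z-z(p))$ at $a_j$ gives
$$z_1^2\sum_{p\ne a_j}m_p\,\theta''(z(p)-z(a_j))=\frac{11z_2^2}{z_1^2}-\frac{8z_3}{z_1}+2G_2z_1^2 .$$
The logarithmic derivative of the right side of the Lemma is therefore
$-12\big(2G_2z_1^2+z_3/z_1-z_2^2/z_1^2\big)=-12\,\cB^{\reg}(a_j,a_j)$.
\end{proof}

\subsection{Comparison with the local theory}
Let $A$ and $C$ now denote the direct sums of the local quantities at $t^*$. Let $q_{\loc}$ be the modulus of the genus 1 local curve.

\begin{Proposition}\label{sew}
The polar parts of $-dz/u$ on $\Sigma'$ are $(1-CK)^{-1}A$. Moreover,
\begin{align}
\log q&=\log q_{\loc}+u^2A\cdot K(1-CK)^{-1}A,\label{sewq}\\
\mu_a&=\mu_{\loc}(t^{*a})\,\det(1-KC)^{-12}\prod_be^{24f_1(t^{*b})-24f_1(t^b)}.\label{sewmu}
\end{align}
\end{Proposition}

\begin{proof}
On the local curves, the odd part of $-dz/u$ is its local counterpart plus a combination $\sum\rho_k\omega_k$. Its regular parts are $\rho$, and its polar parts are $A+C\rho$. By $(\star)$, $\rho=K(A+C\rho)$. This gives the first claim, and taking the $\mathfrak b$-period gives \eqref{sewq}.

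Next, write $\cB_{\loc}(\cdot,a_j)=\sum b_k\phi^k$, where we evaluate at $a_j$ in the coordinate $\zeta_j$. Then $\omega_k(a_j)=b_k$, and Rauch's formula gives $\partial C_{kl}/\partial x_j=b_kb_l$. The argument above, applied to the Bergman kernel of $\Sigma'$, shows
$$\cB^{\reg}(a_j,a_j)-\cB^{\reg}_{\loc}(a_j,a_j)=b\cdot K(1-CK)^{-1}b=-\frac\partial{\partial x_j}\log\det(1-KC).$$
So $\tau$ is a constant times $\tau_{\loc}\det(1-KC)$. Lemma \ref{tau1} gives $\tau_{\loc}^{12}=\Delta(q_{\loc})\,c^3\prod_jd\zeta_j/dz$. Together with \eqref{DW}, this proves \eqref{sewmu} up to a constant.

At $\nu=0$, we have $t^*=t$, $C=0$ and $uA_k=\int_{p_-}^{p_+}\phi_k$. So $u^2A\cdot KA$ is the double integral from $p_-$ to $p_+$ of the difference of the two Bergman kernels, and $q/q_{\loc}\to(\mathsf E_0/\mathsf E)^2$. By Lemma \ref{leadloc}, the right side of \eqref{sewmu} satisfies \eqref{lead}.
\end{proof}

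\subsection{Two rational curves}
Let $\Sigma=\PP^1$. By \eqref{vary}, $dx_j=u\,d\nu/Y_z(a_j)$ along the family. We saw above that $\partial\log q/\partial x_j=1/x_{zz}(a_j)$. So Lemma \ref{tau1} gives
\begin{equation}\label{rat}
\mu_a=\mathrm{const}\cdot\frac{dq}{q\Delta}\,\frac1{\mathcal R}\prod_{\text{poles}}\Big(\frac{d\xi_p}{dz}\Big)^{|m_p|},\quad
\mathcal R=\prod_jY_z(a_j)\sum_j\frac1{x_{zz}Y_z}(a_j).
\end{equation}

In both examples, $Y_z$ is an elliptic function of degree 2, and the leading coefficients of $x_z$ and $Y_z$ at its poles do not depend on $q$. Let $e,e'$ be its zeros, so $Y_{zz}(e)=-Y_{zz}(e')$. Apply Weil reciprocity to the product in $\mathcal R$, and the residue theorem for $dz/(x_zY_z)$ to the sum. We obtain
\begin{equation}\label{weil}
\mathcal R=\mathrm{const}\cdot\prod_pY_z(p)^{|m_p|}\cdot(\Res_e+\Res_{e'})\frac{x_z}{Y_z}\,dz,
\end{equation}
where $p$ runs over the poles of $dx$ at which $Y_z$ is regular.

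\begin{Lemma}\label{poly}
Let $x=p(y)$ be a polynomial of degree $n$ with simple critical points. Let
$$\tilde p(y_0)=u^{-1}\Res_{z=0}\,p\big(y_0+u\theta'(z)\big)\,dz=p'(y_0)+O(u^2).$$
If $y_0$ is the root of $\tilde p$ near $a$, the handle at $a$ has $Y=y_0+u\theta'(z)$, and
$$\mu_a=\frac1{\hbar\,\tilde p\,'(y_0)}\,\frac{dq}{q\Delta}\,.$$
\end{Lemma}

\begin{proof}
Since $\tilde p(y_0)=0$, there is an elliptic function $x$ with a single pole and with $x-p(Y)=O(z)$. As $u\to0$, this cover of the $x$-line tends to $\Sigma$, so it contains $\Sigma^\circ$. We have $Y-y=O(z^n)$. Thus $(Y-y)dx$ has at most a simple pole on $\Sigma^\circ$, and the residue theorem removes it. So $(x,Y)$ is the handle.

At the pole, $\xi=1/y$ has $d\xi/dz=1/u$. By \eqref{weil}, $\mathcal R$ is a constant times $\Res_{z=0}p'(Y)dz=u\tilde p\,'(y_0)$. At $q=0$, we have $u\tilde p(y_0)=p(y_0+\frac u2)-p(y_0-\frac u2)$, and \eqref{lead} gives the constant.
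\end{proof}

The mirror curve of $\C^3$ is $V+W=1$. Put $\alpha_i=\lambda w_i$.

\begin{Lemma}\label{pants}
For the mirror curve of $\C^3$,
$$\mu=\frac{\lambda}{\Theta(\alpha_1)\Theta(\alpha_2)\Theta(\alpha_3)}\,\frac{dq}{q\Delta}\,,\qquad\nu=\frac{M(\alpha)}\lambda\,.$$
\end{Lemma}

\begin{proof}
On the torus, let
$$V=\frac{\Theta(\alpha_1)\Theta(z+\alpha_2)}{\Theta(\alpha_1+\alpha_2)\Theta(z)},\qquad W=\frac{\Theta(\alpha_2)\Theta(z-\alpha_1)}{\Theta(\alpha_1+\alpha_2)\Theta(z)}.$$
Under $z\mapsto z+\log q$, these are multiplied by $e^{-\alpha_2}$ and $e^{\alpha_1}$. So $x=-w_1\log V-w_2\log W$ has no periods on the handle, and $Y=\frac i{w_2}\log V$ has periods $0,-u$. As $\lambda\to0$, the curve tends to $V+W=1$, and we identify $\Sigma^\circ$ with a part of the torus by matching $x$. At the poles $z=-\alpha_2,\alpha_1,0$ of $dx$, we have respectively $W=1$, $V=1$ and $V/W=-1$, just as on $\Sigma$. Hence $Y-y$ vanishes there, and we have found the handle.

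For the same reason, $V$, $W$ and $1/V$ agree to first order with fixed coordinates of $\Sigma^\circ$ at the three poles. The product of their $z$-derivatives is $1/\prod_i\Theta(\alpha_i)$. Apart from $e$ and $e'$, the form $x_zdz/Y_z$ has a pole only at $z=\alpha_1$, with residue $-w_2/Y_z(\alpha_1)$. So $\mathcal R$ is constant by \eqref{weil}.

Let $\mathsf s_i=2\sinh(\alpha_i/2)$. At $q=0$,
\begin{equation}\label{nodes}
V(p_\pm)=-e^{\pm\alpha_2/2}\,\mathsf s_1/\mathsf s_3,\qquad W(p_\pm)=-e^{\mp\alpha_1/2}\,\mathsf s_2/\mathsf s_3 .
\end{equation}
In the coordinate $\log V$, the two factors in the denominator of \eqref{lead} are $\mathsf s_2^2$ and $i\mathsf s_1\mathsf s_3/\mathsf s_2$. This fixes the constant in \eqref{rat}.

Finally, $2\pi i\lambda\nu=\oint_{\mathfrak a}\log V\,d\log W$. On the $\mathfrak a$-cycle,
$$\theta(z)=\mathrm{const}-\frac z2-\sum_{n\neq0}\frac{e^{nz}}{n(1-q^n)},$$
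and multiplying the two Fourier series gives $\lambda\nu=M(\alpha)$.
\end{proof}

\subsection{Twisting}
Let $\Sigma$ depend holomorphically on parameters $w$, and let $L$ be a tuple of classes in $H^2(S,\C)$. Evaluate $K$, $t^a$ and $x(a)$ at $w+L$, so that they take values in $H$. For a series $F$ satisfying (P1) and (P2), and with $\epsilon^2=0$, consider
\begin{equation}\label{twist}
\Big[\exp\Big(\frac\hbar2\sum K^{ab}_{kl}\,\partial^a_k\partial^b_l\Big)\prod_ae^{\cL_{x(a)}}\big(\cD_0(1+\epsilon F)\big)(\bt^a)\Big]_{\bt^a=t^a}.
\end{equation}
The two derivatives are contracted with the class $K^{ab}_{kl}$ pushed forward along the diagonal of $S\times S$. The scalar part of $x(a)$ acts trivially by (P1), and the dilaton equation is used to evaluate at $t_1^a$. Let $\cT[F]$ be the coefficient of $\epsilon$ in the logarithm of \eqref{twist}. It is linear in $F$. Since $t^a_0=0$, it is a finite sum over graphs in each genus.

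\begin{Proposition}\label{master}
We have
$$\cT[\cP_\beta]=\sum_a\Res_{q=0}\ \mu_a\exp\int_S\Phi_a(\nu+\beta,w+L).$$
Suppose $L=0$ and we evaluate instead at $t^a+\gamma v^a$ with $\gamma\in H^2$. Then the part linear in $\gamma$ is obtained by inserting the factor $(\gamma\cdot\beta)\ v\cdot(1-CK)^{-1}A$.
\end{Proposition}

\begin{proof}
Fix $a$ and $\nu$. By \eqref{flow}, the function to be differentiated is $\exp\big(\hbar^{-1}\int_SG(\bt)\big)\cdot J(t)$, where
$$G=\sum_bf_0(t^b)+\hbar\,\Phi(\nu,t^a)+\hbar\,\nu\,x(a),\qquad J=\mu_{\loc}(t^a)\prod_be^{24f_1(t^b)},$$
and $G$ is evaluated at $\nu+\beta$. Write $\log J(t)=\int_S\mathsf p\log J(\bt)$, and expand the result as the exponential of a sum over connected Feynman graphs. The weight of a graph is the integral over $S$ of its scalar weight, evaluated on $H$-valued arguments, with a factor $c_2(S)=24\mathsf p$ for each loop and a factor $\mathsf p$ for each $J$-vertex.

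Since $\mathsf p^2=0$, only three kinds of graphs survive. As $G'=B$ and $G''=C$, they are summed by the solution $t^*$ of \eqref{fixed}. The trees with one $J$-vertex give $\log J(t^*)$. The graphs with one loop give $-12\log\det(1-KC)$. By \eqref{sewmu}, these two together produce $\mu_a$. The remaining trees give $\hbar^{-1}\int_S\widetilde G$, where
$$\widetilde G=G(t^*)-\tfrac12B\cdot KB,\qquad\partial_t\widetilde G=B(t^*),\qquad\partial_\nu\widetilde G=(\partial_\nu G)(t^*).$$
At $\nu=0$, we have $t^*=t$, so $\widetilde G/\hbar$ satisfies both initial conditions in \eqref{Phi}. Also $\partial_\nu t^*=\hbar K(1-CK)^{-1}A$, so $\partial_\nu^2\widetilde G=-\hbar\log q$ by \eqref{sewq}. Hence $\widetilde G=\hbar\Phi_a$. The second claim follows from $\partial_\nu\partial_t\widetilde G=\hbar(1-CK)^{-1}A$.

To justify the formal expansion, replace $K$ by $\kappa K$. Each coefficient of $u$ on either side is holomorphic in $\kappa$ for $|\kappa|\le1$, and we have matched their Taylor series in $\kappa$.
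\end{proof}

\section{Descendents}\label{compare}

\subsection{Overview}
Let $\bt^{(k)}$ be obtained from $\bt$ by multiplying $\br$ by $k$ and $s$ by $k^2$.

\begin{Theorem}\label{desc}
For every effective $\beta$,
$$\cF_\beta(\bt)=\sum_{k|\beta}\frac1k\,\cP_{\beta/k}(\bt^{(k)};ku).$$
\end{Theorem}

Let $\delta$ be the difference of the two sides. The substitution $(\bt,u)\mapsto(\bt^{(k)},ku)$ preserves $\cD_0$ and the equations \eqref{hirota}. By Proposition \ref{cand}, $\delta$ satisfies (P1)--(P3). By the string and dilaton equations, it suffices to prove $\delta=0$ at $t_0=t_1=0$.

We grade by
$$\deg u=\deg\br_k=1,\qquad\deg s_k=2,\qquad\deg t_k=0,$$
and write $\delta=\sum_{d\geq-2}\delta_d$. Each graded piece of a series of Hirota type is of Hirota type.

\subsection{Induction}
Write $\beta=m\alpha$ with $\alpha$ primitive and $\alpha^2=2h-2$. Both sides vanish if $h<0$. We use induction on $m$, and then on $h$.

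By (P3), we may take $S$ to be an elliptic $K3$ surface whose Picard group is generated by a section $\mathsf e$ and the components $E_0,E_1$ of a fiber of type $I_2$, with $\mathsf e\cdot E_i=i$. We take $\alpha=\mathsf e+h(E_0+E_1)$, so $\alpha\cdot E_i=i$. Proposition \ref{geomhir} applies to both curves, with a general ample class $A$.

The class $\beta+jE_i$ has divisibility $\gcd(m,j)$. It has positive degree on the fibers. So either it is effective, or both sides of Theorem \ref{desc} vanish for it. If $m|j$, its square is smaller than $\beta^2$ unless $j\in\{0,im\}$. Finally, $\beta+mE_1$ is the reflection of $\beta$ in $E_1$. By induction and Propositions \ref{geomhir} and \ref{cand}, the series
\begin{equation}\label{two}
\delta(\bt+rE_0)\qquad\text{and}\qquad\delta(\bt+rE_1)+\delta(\bt-rE_1)
\end{equation}
are of Hirota type, for $\br_k$ orthogonal to $E_0$ and $E_1$ respectively. The divisor equation for $E_i$ reads
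\begin{equation}\label{div}
(\partial_{r_0}-T_1-T_2)\,\delta=im\,\delta,
\end{equation}
where $T_1=\sum_{k\geq1}t_{k+1}\partial_{r_k}$ and $T_2=-2\sum_{k\ge0}r_{k+1}\partial_{s_k}$.

\subsection{Reduction to descendents of $1$}

\begin{Lemma}\label{step1}
The series $\delta$ depends only on $u$, the $t_k$, and the numbers $\beta\cdot\br_k$.
\end{Lemma}

\begin{proof}
Take $i=0$, and suppose some $\delta_d$ depends on $r$ or $s$. Let $W$ be its part of lowest order in $t$ which does so. By \eqref{div}, $(\partial_{r_0}-T_2)W=0$. Write $W=W_0+\cdots+W_n$ by degree in $s$, with $W_n\neq0$.

We have $\partial_{r_0}W_n=0$, so $W_n$ is independent of $r$ by Lemma \ref{rigid}. Hence $n>0$. Next, $\partial_{r_0}W_{n-1}=T_2W_n$ is independent of $r_0$. By Lemma \ref{rigid} again, $W_{n-1}$ is independent of $r$. Then $T_2W_n=0$, which contradicts $n>0$.

So $\delta$ is independent of $s$, and $\partial_k(E_0)\delta=0$ for all $k$. By (P3), $E_0$ may be replaced by any class of square $-2$ in $\beta^\perp$. These classes span $\beta^\perp$.
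\end{proof}

\begin{Lemma}\label{step2}
If $\delta\neq0$, there are $g\ge0$ and a nonzero polynomial $\varphi(t_2,\ldots,t_{g+1})$ of weight $g$ such that
$$\delta=\hbar^{g-1}\varphi(t)\,(1+\beta\cdot\br_0)+(\text{terms of degree}\geq2g).$$
\end{Lemma}

\begin{proof}
By Lemma \ref{step1}, we may restrict to $\br_k=r_kE_1$. Let $\nabla=\partial_{r_0}-T_1$, so $\nabla\delta_{d+1}=m\delta_d$. Only even powers of $u$ occur, so \eqref{two} shows that $\delta_d$ is of Hirota type for even $d$. By Lemma \ref{rigid} and induction on the order in $t$, a series of Hirota type killed by $\nabla^2$ is independent of $r$.

Let $d$ be minimal with $\delta_d\ne0$. If $d$ were odd, $\delta_{d+1}$ would be independent of $r$, forcing $\delta_d=0$. So $d=2g-2$ and $\delta_d=\hbar^{g-1}\varphi(t)$, where $\varphi$ has weight $g$ by (P2). The series $\delta_{d+2}-\frac12m^2r_0^2\delta_d$ is of Hirota type and is killed by $\nabla^2$. It is therefore killed by $\nabla$, which gives $\delta_{d+1}=mr_0\delta_d$.
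\end{proof}

Lemma \ref{poly} for $p=y^2/2$ gives $\cP_\beta(0)=\hbar^{-1}\Coeff_{q^{\beta^2/2}}\Delta^{-1}$. So the case $g=0$ is excluded by the Yau-Zaslow formula in all classes \cite{KMPS}.

\subsection{Witten's class}
It remains to exclude $g\ge1$. Let $\Sigma$ be the curve $x=p(y)$ of Lemma \ref{poly}, with $p$ monic of degree $n\geq2g+3$. By \cite[Theorem 7.1]{DNOPS} and Teleman's classification \cite{Tel}, the graph sum with edge weights $K$ and vertex weights $t^a$ is, up to scalar normalizations, the shifted Witten $n$-spin class $\Omega$. Its state space is $\C[y]/(p')$. Let $v(y)$ have degree at most 1. A leg carrying $v$ has weight $v^a$, the regular part of $v(y)dy$ at $a$.

By \cite[Section 1]{PPZ}, $\Omega_{g,1}(v)$ has degree at most $((n-2)(g-1)+1)/n$, which is less than $g$. Hence, for $\gamma\in H^2$,
\begin{equation}\label{witten}
\int_{[\Mbar_{g,1}(S,\beta)]^{\red}}\mathrm{ev}^*\gamma\cdot\Omega_{g,1}(v)=0 .
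\end{equation}

Let $\cT_v[F]$ be the coefficient of $\hbar^{g-1}$ in the part linear in $\gamma$ considered in Proposition \ref{master}. We claim that \eqref{witten} is $\cT_v[\cF_\beta]$. By the splitting formula for the reduced class, this holds if ancestors are used in \eqref{twist} in place of descendents. The two potentials differ by the quantization of the genus 0 two point operator of $S$, see \cite[Theorem 5.1]{Giv2}. That operator acts only on $H$, so it commutes with the $R$-matrix of $\Omega$, and the quantizations commute up to a scalar. It does not change primary invariants in the stable range. This proves the claim.

We can also evaluate $\cT_v[\cP_\beta]$. By Proposition \ref{sew} and the residue theorem on $\Sigma^\circ$,
$$v\cdot(1-CK)^{-1}A=u^{-1}\Res_{z=0}\Big(\int^yv\,dy\Big)dz=v(y_0).$$
By Lemma \ref{poly}, the sum over $a$ in Proposition \ref{master} contains the factor
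$$\sum_{\tilde p(y_0)=0}\frac{v(y_0)}{\tilde p\,'(y_0)}\,,$$
which vanishes since $\deg\tilde p\geq3$. The terms with $k>1$ vanish in the same way. Therefore $\cT_v[\delta]=0$.

The operator in \eqref{twist} and the series $\cD_0$ have degree 0, so only $\delta_{2g-1}$ contributes to $\cT_v[\delta]$. This term already has genus $g$. So the graph is a tree whose other vertices have genus 0. A leaf of genus 0 contributes zero because $t^a_0=0$, and only the one vertex graphs remain. Choosing $\gamma\cdot\beta\ne0$ and using the dilaton equation, we find
\begin{equation}\label{rel}
\sum_av(a)\,J_a=0,\qquad J_a=(1-t^a_1)^{2-2g}\,\varphi\Big(\frac{t^a_2}{1-t^a_1},\frac{t^a_3}{1-t^a_1},\ldots\Big).
\end{equation}

Now take $p=c_2y^2+c_3y^3+\cdots+y^n$. At the critical point $0$, put $\eta=\zeta/\sqrt{2c_2}$ and expand $y=\eta+\sum_{k\ge2}b_k\eta^k$. Then $b_k$ is $-c_{k+1}/2c_2$ plus a polynomial without constant term in $c_3/c_2,\ldots,c_k/c_2$. We have
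$$(1-t_1)^{-2}=2c_2,\qquad\frac{t_k}{1-t_1}=-\frac{(2k-1)!!\,b_{2k-1}}{(2c_2)^{k-1}}\,.$$
Since $\varphi\ne0$ has weight $g\geq1$, the product $c_2J_0$ is a nonzero polynomial without constant term in $c_3/c_2,\ldots,c_{2g+2}/c_2$. So, for general $c_3,\ldots,c_{n-1}$, the function $c_2J_0$ has a pole at $c_2=0$.

As $c_2\to0$, exactly one other critical point $y_1\sim-2c_2/3c_3$ tends to $0$, and the rest remain simple. Take $v=y-y_1$ in \eqref{rel}. The term of $y_1$ vanishes, the term $-y_1J_0$ is unbounded, and all other terms are bounded. This contradiction proves Theorem \ref{desc}.\qed

\section{Theorems 1 and 2}\label{end}

\subsection{Proof of Theorem \ref{toric}}
We apply virtual localization \cite{GP} to $Z$, as in \cite{CGT}. The 2-form is pulled back from $S$, so a fixed locus contributes to the reduced class only if a single vertex carries $\beta$. The fixed points $a\in X$ give sections of $Z\to S$, and all edges lie in fibers. The graph sum is therefore that of $X$, with two changes. The parameters $w$ are replaced by $w+L$, and the theory of a point at each vertex is replaced by $\cD_0(1+\epsilon\cF_\beta)$.

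The vertex integrals are twisted by the normal bundles of the sections. We remove the twist by the quantum Riemann-Roch theorem \cite{CG}. Its proof uses only Grothendieck-Riemann-Roch on the universal curve and the splitting formula, so it applies to the reduced theory. Its terms of order $-1$ in the loop variable, together with the Novikov weight of the section, give the flow $e^{\cL}$ along the first two terms of \eqref{canon}.

In proving his formula for the equivariant theory of $X$, Givental \cite{Giv1,Giv2} rewrites this graph sum. He applies the string flow along the $O(Q)$ part of the canonical coordinate at each vertex, and sums the resulting chains and tails. Up to a scalar factor, the result has the form \eqref{twist}, with edge and vertex weights given by the $R$-matrix of $X$. The rewriting is an identity between the operators acting on the vertex series. It therefore remains valid with coefficients in $H$.

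By Fang, Liu and Zong \cite[Section 7.1]{FLZ}, the Frobenius algebra and the $R$-matrix of $X$ are those of the mirror curve. In other words, these edge and vertex weights are the $K$ and $t^a$ of $\Sigma$. (For $\C^3$, this is Stirling's expansion of the Beta integral $\int V^{w_1/\psi}W^{w_2/\psi}\,d\log V$.) Hence
$$\mathsf F_\beta(Z)=\cT[\cF_\beta].$$

Now insert Theorem \ref{desc}. The map $\bt\mapsto\bt^{(k)}$ is an automorphism of the algebra $H$ which multiplies $\int_S$ by $k^2$. It carries the operator \eqref{twist} for $(L,u)$ to the operator for $(kL,ku)$. Proposition \ref{master} completes the proof.\qed

\subsection{Proof of Theorem \ref{main}}
For $X=\C^3$, the argument above uses only quantum Riemann-Roch, which depends only on the Chern character of $N$. So Theorem \ref{toric} applies whether or not $N$ splits. The form $\mu$ is given by Lemma \ref{pants}, and it remains to find the Hessian of $\Phi(\nu,w)$. All differentials below are taken at fixed $\lambda$ and on the plane $\sum_idw_i=0$.

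From $\D\theta(z)=-\sum_{n\ge1}q^n(1-q^n)^{-2}(2\cosh nz-2)$ and $\lambda\nu=M(\alpha)$, we obtain
\begin{equation}\label{dnu}
d\nu=\D\nu\,d\log q-\sum_i\D\theta(\alpha_i)\,dw_i .
\end{equation}
We claim
\begin{equation}\label{dPhi}
d(\partial_\nu\Phi)=-\log q\,d\nu-\sum_i\theta(\alpha_i)\,dw_i .
\end{equation}
The right side is closed by \eqref{dnu}, and the $d\nu$ terms agree by \eqref{Phi}. So it suffices to check \eqref{dPhi} at $\nu=0$. Let $\ell_1$ and $\ell_2$ be the averages of $\log V$ and $\log W$ over $p_\pm$. For $x=-w_1\log V-w_2\log W$,
$$\frac1u\int_{p_-}^{p_+}x\,dy=-w_1\ell_1-\frac1\lambda\int_{p_-}^{p_+}\log W\,d\log V,$$
whose differential is $-\ell_1dw_1-\ell_2dw_2$. By \eqref{nodes}, $\ell_i=\log(-\mathsf s_i/\mathsf s_3)$. For this primitive,
$$x(a)=-w_1\log w_1-w_2\log w_2-w_3\log(-w_3).$$
Passing to the normalization \eqref{canon} replaces $-\mathsf s_3$ by $\mathsf s_3$, which proves \eqref{dPhi}.

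Let $\Phi_{ww}$ be the Hessian in $w$ at fixed $\nu$. It vanishes at $q=0$. Differentiating \eqref{dPhi} in $w$ at fixed $\nu$, and using \eqref{dnu}, gives
$$\D\Phi_{ww}=-\lambda\,\D\nu\sum_i\theta'(\alpha_i)\,dw_i^2-\Big(\sum_i\D\theta(\alpha_i)\,dw_i\Big)^2 .$$
Therefore
$$\int_S\Phi(\nu+\beta,w+L)=-\frac{\beta^2}2\log q-\sum_i(L_i\cdot\beta)\,\theta(\alpha_i)+\Psi(\alpha).$$
The term $k$ of Theorem \ref{toric} is obtained by replacing $(\beta,L,\lambda)$ with $(\beta/k,kL,k\lambda)$. This is Theorem \ref{main}.\qed

\subsection{Proof of Corollary \ref{line}}
Apply Theorem \ref{main} to $N=L\oplus\mathcal O_S\oplus L^{-1}$ with weights $(1,T,-1-T)$, and substitute $u/T$ for the genus variable. Divide by $(-T)^{L\cdot\beta}$ and let $T\to\infty$. In genus $g$, the last two summands contribute $T^{g-1}(-T)^{g-1+L\cdot\beta}$ to leading order. So the left side tends to the left side of Corollary \ref{line}.

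On the right, $\alpha_1=ku/T$ tends to $0$, while $\alpha_2=ku$ and $\alpha_3\to-ku$. We have
$$\Theta(\alpha_1)\sim\alpha_1,\qquad\theta'(\alpha_1)\sim1/\alpha_1,\qquad M(\alpha)\sim\alpha_1\,\D\theta(ku).$$
Substituting these limits gives the stated formula.\qed

\end{document}
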